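\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Symplectic classification of Milnor fibres of singularities of corank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Milnor fibres of isolated hypersurface singularities $f(x,y)+z_1^2+\dots+z_{n-1}^2$ of dimension $n\geq3$. For $n=3$ these are the smoothings of isolated compound $A$ singularities. Our main result is that two such Milnor fibres are symplectomorphic if and only if the two plane curve germs are topologically equivalent.

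The proof goes through quivers with primitive potentials. We show that the Fukaya category of the Milnor fibre is generated by vanishing cycles and determines the Fukaya--Seidel category of $f$. Then we prove that the latter category determines the topological type of $f$, although its Euler form does not.
\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Motivation.}
The Milnor fibre of an isolated hypersurface singularity is an exact symplectic manifold. A basic problem is to decide how much of the singularity this manifold remembers. We solve it for singularities of corank at most two and dimension $n\geq 3$. By the splitting lemma, their Milnor fibres have the form
\[
M^n_f=\{f(x,y)+z_1^2+\dots+z_{n-1}^2=\varepsilon\}\cap(\text{small ball}),
\]
where $f$ is a reduced singular plane curve germ. We always attach a cylindrical end to $M^n_f$. The $3$-fold $M^3_f$ is the conic fibration $uv=\varepsilon-f(x,y)$.

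The smooth structure remembers little. For irreducible $f$ with Milnor number $\mu$, the manifold $M^3_f$ is a punctured connected sum of $\mu/2$ copies of $S^3\times S^3$. Du Bois and Michel \cite{DM} showed that even the integral Seifert form does not determine the topological type of a reducible $f$.

\medskip
Earlier symplectic results concern weighted homogeneous equations. Uebele \cite{Ue}, Evans and Lekili \cite{EL}, and Adaloglou, Pasquotto and Zanardini \cite{APZ} computed symplectic cohomology for families of invertible polynomials, and used it to distinguish their contact links. For weighted homogeneous singularities there are also generation theorems for the Fukaya category, see \cite{Se08}, \cite{LU}. To our knowledge, no classification was available for general $f$.

The closest work on arbitrary plane curves is combinatorial. Fomin, Pylyavskyy, Shustin and Thurston \cite{FPST} attach a quiver to a real morsification of $f$. Casals \cite{Ca} proved that, for malleable morsifications, its mutation class determines the integral monodromy module, and hence the topological type when $f$ is irreducible.

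\subsection{Milnor fibres up to symplectomorphism.}
All categories are linear over $\CC$ and $\ZZ$-graded. Let $\mathcal F(M)$ be the Fukaya category of closed exact graded spin Lagrangians in $M$. Let $\TT(f)$ be the derived Fukaya--Seidel category of $f$.

\begin{theorem}\label{main}
Let $f,f'$ be reduced singular plane curve germs and let $n\geq3$. The following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $f$ and $f'$ are topologically equivalent;
\item $M^n_f$ and $M^n_{f'}$ are symplectomorphic;
\item $\mathcal F(M^n_f)$ and $\mathcal F(M^n_{f'})$ are Morita equivalent;
\item $\TT(f)$ and $\TT(f')$ are equivalent as triangulated categories.
\end{enumerate}
\end{theorem}

Our second result is a step in the proof. It needs no homogeneity assumption on $f$.

\begin{theorem}\label{generation}
For $n\geq3$, every object of $\mathcal F(M^n_f)$ lies in the triangulated category generated by a distinguished basis of vanishing cycles.
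\end{theorem}

\noindent\emph{Remark:} Theorem \ref{main} is about Milnor fibres. We do not classify their contact boundaries.

\subsection{Primitive potentials and the plan of the proof.}
Our starting point is an idea of Abrikosov \cite{Ab}, who aimed to describe Fukaya categories of certain conic fibrations by finitely many constants. Attach a $2$-cell to a quiver along each chordless cycle. Coefficients of these cycles in a potential form a $2$-cochain, and rescaling the arrows changes it by a coboundary.

For a suitable quiver of $f$ this complex is contractible. Vanishing of $H^2$ identifies the algebra of vanishing cycles. Vanishing of $H^1$ shows that an auxiliary grading on this algebra is essentially unique, so an equivalence of Fukaya categories must respect it. The proof follows the scheme
\[
(a)\xrightarrow{\ \S\ref{secFS}\ }(b)\xrightarrow{\ \S\ref{secFS}\ }(c)
\xrightarrow{\ \S\ref{secgen},\ \S\ref{secgr}\ }(d)\xrightarrow{\ \S\ref{sectop}\ }(a).
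\]
In the last step we realize an arbitrary full exceptional collection of $\TT(f)$ by curves on the Milnor fibre of $f$. These curves produce concordances between the branches of $f$ and of $f'$.

Several other ideas are borrowed. Recovering a derived category from a grading goes back to Amiot and Oppermann \cite{AO}, and uniqueness of a grading is also central in \cite{Ca}. Section~\ref{secgen} extends Seidel's treatment of $T^*S^n$ by the graded Kronecker quiver \cite{Se04}. Lemma~\ref{le} is due to L\^e \cite{Le}.

\section{Divides and their potentials.}

\subsection{Scannable divides.}
A \emph{real morsification} of a real germ $f$ is a small real deformation whose critical points are all real and non-degenerate, with all saddles on the zero level. Its real zero set in a small disk is its \emph{divide} $D$. A \emph{region} is a component of the complement of $D$ that does not reach the boundary of the disk. We write $v$ for nodes of $D$, $M$ for negative regions and $P$ for positive regions.

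\begin{definition}
A divide is \textbf{scannable} if it consists of strands running from left to right, with neighbouring strands crossing at distinct abscissae. At the far left and far right, some disjoint pairs of neighbouring strands are joined by U-turns. The other ends go to the boundary.
\end{definition}

Every plane curve singularity is topologically equivalent to one with real branches that has a morsification with a scannable divide (Couture and Perron \cite{CP}, using the construction of \cite{GZ}; see also \cite[Section 11]{FPST}). From now on $D$ is such a divide.

The quiver $Q_D$ has a vertex for each node and each region. It has an arrow $M\to v$ or $v\to P$ for each corner of a region. It has an arrow $P\to M$ for each edge of $D$ separating two regions.

Each region lies in one row between neighbouring strands. It extends between two consecutive nodes or U-turns of that row. So a region has at most one corner at a given node, and two regions share at most one edge. Thus $Q_D$ has no multiple arrows. It is connected, because its underlying graph is a Dynkin diagram of $f$ \cite{AGV}.

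\subsection{The complex of chordless cycles.}
Each end $v$ of an edge separating $M$ and $P$ gives a triangle $M\to v\to P\to M$. These are all the chordless oriented cycles. Indeed, any oriented cycle contains a path $M\to v\to P$. The two corners are adjacent at $v$, so there is an arrow $P\to M$, which is a chord unless the cycle is this triangle.

\begin{definition}[cf. \cite{Ab}]
A potential on $Q_D$ is \textbf{primitive} if it is a combination of all chordless cycles with nonzero coefficients. The complex $\mathcal C(D)$ is obtained from $Q_D$ by attaching a $2$-cell along each chordless cycle.
\end{definition}

Let $W_D$ be the sum of the counterclockwise triangles minus the sum of the clockwise ones.

\begin{lemma}\label{complex}
The complex $\mathcal C(D)$ is contractible. Consequently:
\begin{enumerate}[label=(\alph*)]
\item a rescaling of arrows takes any primitive potential to $W_D$;
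\item an integer function on arrows whose sum along every chordless cycle is zero is the coboundary of a function on vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be the union of the nodes and the closed regions. It is connected, since $Q_D$ is. Every point outside $U$ can be joined to the boundary of the disk outside $U$. Hence $U$ is contractible.

Divide each region into sectors, one for each of its edges. The two sectors at an edge separating two regions form two cells of $\mathcal C(D)$. Every other sector collapses from its edge onto the adjacent arrows. So $U$ deformation retracts onto $\mathcal C(D)$. Claims (a) and (b) say that $H^2(\mathcal C(D),\CC^\times)$ and $H^1(\mathcal C(D),\ZZ)$ vanish.
\end{proof}

\subsection{The Jacobian algebra is finite-dimensional.}
Let $J_D$ be the path algebra of $Q_D$ modulo the cyclic derivatives of $W_D$. Let $A=A_D$ be its quotient by the arrows $P\to M$. So $A$ is generated by the arrows $M\to v\to P$, and the two paths given by the ends of an edge are equal.

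The quiver of $A$ has no paths of length three, so $A$ has global dimension at most two. Write $\SSS$ for the Serre functor of $D^b(A)$, and put $\theta=\SSS^{-1}[2]$. Then $\theta$ preserves $D^{\leq0}$. By \cite[Section 6]{Ke},
\begin{equation}\label{jac}
J_D\simeq\bigoplus_{p\geq0}H^0(\theta^pA).
\end{equation}

\begin{proposition}\label{finite}
The algebra $J_D$ is finite-dimensional. Hence some power of $\theta$ maps $D^{\leq0}$ into $D^{\leq-1}$.
\end{proposition}

\begin{proof}
It suffices to show that long paths between regions vanish. The class of such a path depends only on the sequence $R_0,\dots,R_k$ of regions it visits. Consecutive regions in this sequence share an edge.

Let $x(R)$ be the abscissa of the right end of $R$. Adjacent regions have different values of $x$. Suppose that $0<j<k$ and that $x(R_j)$ is smaller than both $x(R_{j-1})$ and $x(R_{j+1})$. Then $R_j$ ends at a node $v$, and both edges crossed at $R_j$ end at $v$. So we may choose a representative passing through $v$.

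Apply the derivative of $W_D$ with respect to the arrow $v\to R_{j-1}$ if $R_j$ is negative, and the arrow $R_{j+1}\to v$ if $R_j$ is positive. This relation replaces $R_j$ by the region to the right of $v$. If there is no such region, the path is zero.

The replacement increases $\sum_j x(R_j)$, so it can be repeated only finitely often. Therefore a nonzero path equals one for which $x(R_j)$ first increases and then decreases. Such a path visits each region at most twice. The last claim follows from \eqref{jac}.
\end{proof}

\section{Fukaya--Seidel categories of plane curves.}\label{secFS}

\subsection{Dependence on the topological type.}
Topologically equivalent plane curve germs are joined by an equisingular family \cite{Wa}. Along it, the Milnor number and the multiplicity $m$ are constant. After adding squares, the generic hyperplane section has type $A_{m-1}$ and the lower sections are Morse. So the family is $\mu^*$-constant and has a uniform Milnor ball \cite{Te}. The Milnor fibres then form a deformation of Liouville domains. This proves $(a)\Rightarrow(b)$.

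For $n\geq3$ we have $H^1(M^n_f,\ZZ)=0$. So every symplectomorphism is exact, and the grading structure is unique up to homotopy. An exact embedding of a Liouville domain induces a full embedding of Fukaya categories \cite[Section 7]{Se08}. This proves $(b)\Rightarrow(c)$.

\subsection{Results of Seidel.}
Let $F=M^1_f$. Let $\mathcal B_n$ be the $A_\infty$-algebra of a distinguished basis of vanishing cycles in $M_f^n$. Let $\mathcal A\subset\mathcal B_1$ be the directed subalgebra, and let $\TT(f)$ be the homotopy category of twisted complexes over $\mathcal A$. We use the following facts from \cite[Sections 17--18]{Se08} and \cite{Se10}.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $\TT(f)$ is independent of the morsification and of the distinguished basis. Distinguished bases persist along equisingular families, so $\TT(f)$ depends only on the topological type.
\item\label{S2} For the suspended bases, the directed subalgebra of $\mathcal B_n$ is quasi-isomorphic to $\mathcal A$. As bimodules, $\mathcal B_n/\mathcal A\simeq\mathcal A^\vee[-n]$. For $n\geq2$ this extension of bimodules splits. For $n\geq3$ the algebra $\mathcal B_n$ is quasi-isomorphic to the trivial extension $\mathcal A\oplus\mathcal A^\vee[-n]$.
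\item\label{S3} The last coordinate makes $M_f^n$ a Lefschetz fibration with fibre $M_f^{n-1}$ and vanishing cycles $V_1,\dots,V_\mu,V_1,\dots,V_\mu$. The category $\mathcal F(M^n_f)$ embeds fully faithfully into twisted complexes over the directed algebra of this doubled collection. The generators correspond to the thimbles. The $i$-th vanishing cycle of $M^n_f$ goes to the cone of the unit between the two copies of $V_i$.
\end{enumerate}

\subsection{The directed algebra of a divide.}
The next statement is the known description of a real morsification (cf. \cite{Se01}). We include the argument to show how the constants are fixed.

\begin{proposition}\label{directed}
If $f$ has the divide $D$, then $\TT(f)\simeq D^b(A_D)$. The vanishing cycles of the divide correspond to the indecomposable projective modules.
\end{proposition}

\begin{proof}
In A'Campo's model \cite{AC}, $F$ is a thickening of the trivalent graph obtained by replacing each node of $D$ by a circle. The vanishing cycle of a node is this circle. The vanishing cycle of a region follows its boundary. The cycles are ordered by minima, saddles and maxima. Two cycles cross once on each edge of the graph that they share, so crossings correspond to arrows of $Q_D$.

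Each edge carries at most two cycles, and two cycles never share consecutive edges. The universal cover of $F$ is a thickened tree. So two lifted cycles cross at most once, and three pairwise crossing lifts pass through a common vertex. Hence there are no bigons, and triangles correspond to chordless cycles.

By the formula of A'Campo and Gusein-Zade for the Seifert form \cite{AGV}, the cycles can be oriented so that all generators of $\mathcal A$ have even degree. Parity then forces every triangle to contribute to the product along $M\to v\to P$. There are no higher products, because the order has only three levels.

The degrees of the generators, taken with the opposite sign on arrows $P\to M$, sum to zero along each triangle. By Lemma~\ref{complex}(b) we can shift the cycles so that all degrees vanish. The structure constants are the coefficients of a primitive potential. Lemma~\ref{complex}(a) now gives $\mathcal A\simeq A_D$.
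\end{proof}

\section{Vanishing cycles generate the Fukaya category.}\label{secgen}

This section proves Theorem~\ref{generation}. By Section~\ref{secFS} we may assume $\mathcal A=A=A_D$. Put $\nu=\SSS[1-n]$, so that $\nu^{-1}=\theta[n-3]$. By Proposition~\ref{finite} and adjunction:
\begin{equation}\label{drift}
\begin{aligned}
&\nu^{-1}D^{\leq0}\subset D^{\leq0},&&\nu D^{\geq0}\subset D^{\geq0},\\
&\nu^{-p}D^{\leq0}\subset D^{\leq-1},&&\nu^pD^{\geq0}\subset D^{\geq1}\qquad\text{for }p\gg0.
\end{aligned}
\end{equation}

Let $\mathcal G$ be the category of twisted complexes in \ref{S3}. Its algebra consists of two copies of $A$ glued along the bimodule $\mathcal B_{n-1}\simeq A\oplus A^\vee[1-n]$. So an object of $\mathcal G$ is a quadruple
\[
X=(X_1,X_2,\ \alpha:X_1\to X_2,\ \beta:X_1\to\nu X_2),\qquad X_1,X_2\in D^b(A).
\]
The complex $\hom(X,Y)$ is the homotopy fibre of the map
\begin{equation}\label{homs}
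\begin{aligned}
\hom(X_1,Y_1)\oplus\hom(X_2,Y_2)&\longrightarrow\hom(X_1,Y_2)\oplus\hom(X_1,\nu Y_2),\\
(u_1,u_2)&\longmapsto(\alpha u_1-u_2\alpha,\ \beta u_1-\nu(u_2)\beta).
\end{aligned}
\end{equation}
Consider the exact functor $\delta(Z)=(Z,Z,\id,0)$. The vanishing cycles are the images of the indecomposable projectives, so they generate every $\delta(Z)$. Theorem~\ref{generation} therefore follows from the next two lemmas.

\begin{lemma}
If $X$ represents a closed connected Lagrangian, then $\alpha$ is an isomorphism.
\end{lemma}

\begin{proof}
For a thimble $Y$, Poincar\'e duality in Floer cohomology says that the composition
\[
\Hom^{n-k}(Y,X)\otimes\Hom^k(X,Y)\longrightarrow\Hom^n(X,X)\simeq\CC
\]
is a perfect pairing. The pairing is natural in $Y$. By the five lemma it is perfect for all $Y\in\mathcal G$.

Take $Y=(\nu Z,Z,0,\id)$ and put $C=\Cone(\alpha)$. Cancelling the invertible component in \eqref{homs} gives
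\[
\hom(Y,X)\simeq\hom(\nu Z,C)[-1],\qquad\hom(X,Y)\simeq\hom(C,Z).
\]
Serre duality identifies $\Hom^{n-k}(C,Z)^\vee$ with $\Hom^{k-1}(\nu^{-1}Z,C)$. Hence
\[
\dim\Hom^j(\nu Z,C)=\dim\Hom^j(\nu^{-1}Z,C)\qquad\text{for all }Z\text{ and }j.
\]
Taking $Z=\nu^pA$ shows that $\dim H^j(\nu^{-2q}C)$ does not depend on $q$. It vanishes for large $q$ by \eqref{drift}. So $C=0$.
\end{proof}

\begin{lemma}
If $\alpha$ is an isomorphism, then $X$ is an iterated extension of objects $\delta(Z)$.
\end{lemma}

\begin{proof}
We may assume $X=(X_1,X_1,\id,\beta)$, and we use induction on $\dim H^*(X_1)$. Let $H=H^k(X_1)$ be the lowest nonzero cohomology module.

By \eqref{drift}, the functor $\tau=H^0\nu$ on modules is left exact and nilpotent. The map $\beta$ induces $H\to H^k(\nu X_1)=\tau H$. If this map were injective, so would be all its iterates $H\to\tau^pH$. Hence it has a nonzero kernel $Z$.

Let $u:Z[-k]\to X_1$ be the resulting morphism. Since $\nu X_1\in D^{\geq k}$, we have $\beta u=0$. By \eqref{homs}, the pair $(u,u)$ lifts to a morphism $\delta(Z[-k])\to X$. Its cone again has invertible $\alpha$, and has smaller cohomology.
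\end{proof}

Combining Theorem~\ref{generation} with \ref{S2}, we obtain:

\begin{corollary}\label{morita}
The category $\mathcal F(M^n_f)$ is Morita equivalent to the dg algebra $B=A_D\oplus A_D^\vee[-n]$ with zero differential.
\end{corollary}

\section{The Fukaya category determines $\TT(f)$.}\label{secgr}

We prove $(c)\Rightarrow(d)$. Give $B$ a second grading, called \emph{weight}, in which $A$ has weight $0$ and $A^\vee$ has weight $1$. We need Seidel's lifting theorem \cite{Se12}: a perfect $B$-module $X$ with $\Hom^0(X,X)=\CC$ and $\Hom^1(X,X)=0$ is quasi-isomorphic to a weight-graded module.

Let $D',A',B'$ be the corresponding data for $f'$, and assume (c). By Corollary~\ref{morita} there are perfect $B$-modules $X_i$, indexed by the vertices of $Q_{D'}$, which generate and satisfy
\[
\Hom^*\Big(\bigoplus X_i,\bigoplus X_i\Big)\simeq B'.
\]
Each $X_i$ has one-dimensional self-extensions in degrees $0$ and $n$, and no others. So we may take it weight-graded. Then the dg endomorphism algebra $E$ of $\bigoplus X_i$ is weight-graded as well.

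\begin{proposition}\label{weights}
After shifting the weights of the $X_i$, the algebra $E$ is quasi-isomorphic to $B'$ as a weight-graded algebra.
\end{proposition}

\begin{proof}
We have $H^0(E)=A'$. The nonzero spaces $\Hom^0(X_i,X_j)$ with $i\neq j$ are one-dimensional and correspond to the arrows of $Q_{D'}$. So each has a weight. Record these weights as a function on arrows, with the opposite sign on arrows $P\to M$.

The product along each path $M\to v\to P$ is nonzero in $A'$. Hence this function sums to zero along each chordless cycle. By Lemma~\ref{complex}(b) we can shift the $X_i$ so that $H^0(E)$ has weight $0$.

The algebra $B$ has a non-degenerate trace supported in degree $n$ and weight $1$. So for perfect modules, the duality between $\Hom^k(X,Y)$ and $\Hom^{n-k}(Y,X)$ pairs weight $w$ with weight $1-w$. Therefore $H^n(E)$ has weight $1$.

Thus degree equals $n$ times weight on all of $H^*(E)$. In a weight-graded minimal model, the operation $m_k$ preserves weight and has degree $2-k$. It follows that $m_k=0$ for $k\neq2$.
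\end{proof}

The $X_i$ and their weight shifts are compact generators of the derived category of weight-graded $B$-modules. By Proposition~\ref{weights}, this category is equivalent to the corresponding category for $B'$, compatibly with weight shifts. The equivalence preserves perfect modules. It also preserves modules with finite-dimensional total cohomology, since these are the $Y$ for which $\Hom^*(X,Y)$, summed over all weights, is finite-dimensional for every perfect $X$.

Now subtract $n$ times the weight from the cohomological degree. Weight-graded dg $B$-modules become complexes of graded modules over the ordinary self-injective algebra $A\oplus A^\vee$. The quotient of its bounded derived category by perfect complexes is its stable category of graded modules. Since $A$ has finite global dimension, Happel's theorem \cite{Ha} identifies this stable category with $D^b(A)$. The same holds for $A'$. Hence $\TT(f)\simeq\TT(f')$.

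\section{The category $\TT(f)$ determines the topological type.}\label{sectop}

It remains to prove $(d)\Rightarrow(a)$. Let $\partial_1,\dots,\partial_r$ be the boundary components of $F$. They correspond to the branches $f_1,\dots,f_r$, and to the components $K_1,\dots,K_r$ of the link of $f$. We write $\gen$ for the genus of a surface, or of the Milnor fibre of a germ.

\subsection{Exceptional collections as curves.}
Put two stops on each boundary component of $F$. Grade $F$ by the form $dx\wedge dy/df$. Let $\WW$ be the partially wrapped Fukaya category. It is proper and contains the vanishing cycles. We use three standard facts.

\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} Indecomposable objects are classified by homotopy classes of graded arcs and of graded primitive closed curves with indecomposable local systems \cite[Theorem 4.3]{HKK}.
\item\label{W2} Morphisms are Floer cohomology groups \cite{Abo}, \cite{OPS}. For non-homotopic curves of rank one in minimal position, crossings and boundary chords form a basis. Products of crossings count immersed triangles. A closed curve with $s$ self-crossings and a local system of rank $k$ has endomorphisms of total dimension $2k+2sk^2$.
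\item\label{W3} Let $X$ be a simple closed curve $c$ of rank one. The twist $T_X(Y)=\Cone(\hom(X,Y)\otimes X\to Y)$ acts on underlying curves as the Dehn twist $T_c$ \cite[Section 17]{Se08}, \cite{Op}.
\end{enumerate}

The inclusion $\mathcal A\subset\mathcal B_1$ gives a functor $\rho:\TT(f)\to\WW$. By \ref{S2} there are exact triangles
\begin{equation}\label{triangle}
\hom(X,Y)\longrightarrow\hom(\rho X,\rho Y)\longrightarrow\hom(Y,X)^\vee[-1].
\end{equation}

The Euler pairing of a closed curve with an arc is their intersection number. Hence $\rho$ induces a homomorphism $K_0(\TT(f))\to H_1(F)$ that sends each curve to its class. It is an isomorphism, since the vanishing cycles form a basis of both groups.

Up to sign and transposition, it takes the Euler form $\chi$ to the Seifert form and $\chi-\chi^{\mathrm t}$ to the intersection form. The \emph{radical} of the intersection form is spanned by the $\partial_j$ and has rank $r-1$. For $j\neq k$, the number $|\chi(\partial_j,\partial_k)|$ is the intersection multiplicity of $f_j$ and $f_k$.

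\begin{proposition}\label{curves}
Let $E_1,\dots,E_\mu$ be any full exceptional collection in $\TT(f)$. Then:
\begin{enumerate}[label=(\roman*)]
\item $\rho E_a$ is a simple closed curve $c_a$ of rank one, and the $c_a$ form a basis of $H_1(F)$;
\item for $a<b$, the map $\Hom^*(E_a,E_b)\to\Hom^*(\rho E_a,\rho E_b)$ is bijective, so its source has dimension equal to the geometric intersection number of $c_a$ and $c_b$;
\item $T_{c_1}\cdots T_{c_\mu}$ is the monodromy of $f$, relative to $\partial F$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{triangle}, the endomorphisms of $\rho E_a$ are one-dimensional in degrees $0$ and $1$, and zero otherwise. In particular, $\rho E_a$ is indecomposable.

The vanishing cycles have no morphisms to or from the small arcs around the stops, so the same is true of $\rho E_a$. Any arc has a boundary chord to or from one of these small arcs. So $\rho E_a$ is a closed curve by \ref{W1}, and \ref{W2} gives $k=1$ and $s=0$. The classes of the $E_a$ form a basis of $K_0$, which proves (i). Part (ii) follows from \eqref{triangle} and \ref{W2}.

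For (iii) we use the usual factorization of the twist along a functor (cf. \cite{HS}). Given $Y\in\WW$, let $Z\in\TT(f)$ represent $\hom(\rho(-),Y)$, with counit $u:\rho Z\to Y$. Starting from $Z_\mu=Z$ and $Y_\mu=Y$, define
\[
Z_{a-1}=\Cone\big(\hom(E_a,Z_a)\otimes E_a\to Z_a\big),\qquad Y_{a-1}=T_{\rho E_a}Y_a.
\]
We claim that there are maps $u_a:\rho Z_a\to Y_a$, with cone isomorphic to $\Cone(u)$, which induce $\hom(E_j,Z_a)\simeq\hom(\rho E_j,Y_a)$ for $j\leq a$.

Take $u_\mu=u$, and suppose $u_a$ is given. The case $j=a$ identifies the first terms of the two defining cones. This gives $u_{a-1}$ with the same cone. For $j<a$ the required isomorphism follows from (ii) and the five lemma.

Fullness gives $Z_0=0$. So $T_{\rho E_1}\cdots T_{\rho E_\mu}Y\simeq\Cone(u)$, which is independent of the collection. By \ref{W1} and \ref{W3}, the product of Dehn twists acts on all arcs as it does for a distinguished basis. A mapping class relative to the boundary is determined by its action on arcs.
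\end{proof}

Given such a collection, form the Lefschetz fibration
\[
X=(F\times\mathbb D)\cup(\text{$2$-handles along the curves }c_a\times\{e^{it_a}\}),
\]
where $\mathbb D$ is the unit disk. By (i), $X$ is a homology ball. By (iii), its boundary is $S^3$, and $\partial F\times\{0\}$ is the link of $f$. We identify $F$ with $F\times\{0\}$. Each $c_a$ bounds a \emph{thimble} in $X$, made of $c_a\times[0,1]e^{it_a}$ and the core of the handle.

\subsection{Alexander polynomials of branches.}
We recall the theorem of Fox and Milnor \cite{FM}, whose proof is homological. Suppose two knots in homology spheres cobound a locally flat annulus in a homology cobordism. Then the product of their Alexander polynomials has the form $\pm t^kp(t)p(t^{-1})$.

\begin{lemma}[L\^e]\label{le}
If the product of the Alexander polynomials of two branches has this form, then the branches are topologically equivalent. Smooth branches are allowed.
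\end{lemma}

\begin{proof}
Let $\beta_0<\dots<\beta_g$ be the minimal generators of the semigroup of a branch. They determine its topological type, and by \cite{Wa}
\[
\frac{\Delta(t)}{t-1}=\frac{\prod_{j=1}^g(t^{n_j\beta_j}-1)}{\prod_{j=0}^g(t^{\beta_j}-1)},
\qquad\beta_0<\beta_1<n_1\beta_1<\beta_2<\dots<n_g\beta_g .
\]
The polynomials $t^N-1$ are independent in $\mathbb Q(t)^\times$ modulo squares. So $\Delta$ modulo squares determines this increasing list of exponents. Finally, the factors of $\Delta$ are cyclotomic and self-reciprocal, so the hypothesis makes the product a square.
\end{proof}

\subsection{Separating one branch.}
Fix an equivalence $\TT(f')\simeq\TT(f)$. It induces an isomorphism $\iota:H_1(F')\to H_1(F)$ preserving $\chi$. So $f$ and $f'$ have the same $\mu$, the same $r$ and the same genus. They also have the same Alexander polynomial $\det(t\chi-\chi^{\mathrm t})$. Lemma~\ref{le} settles the case $r=1$, and $\mu=1$ means that both germs are nodes. Assume that $r\geq2$ and $\mu\geq2$.

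Write $f'=f'_ih$, and move the branch $f'_i$ by a small generic translation. The new curve has the singular points of $f'_i$ and of $h$, and some number $N$ of nodes. Perturb further, so that these points give separate clusters of critical values. We get a distinguished basis for $f'$ containing three consecutive blocks:
\begin{itemize}
\item a distinguished basis $\mathfrak B$ for $f'_i$;
\item a distinguished basis $\mathfrak H$ for $h$;
\item the vanishing cycles $\mathfrak N$ of the $N$ nodes.
\end{itemize}
The block of a smooth germ is empty. Cycles belonging to different singular points are disjoint, so the corresponding objects are orthogonal.

The curves of $\mathfrak N$ cut $F'$ into the Milnor fibres of $f_i'$ and of $h$, each with $N$ disks removed. With suitable orientations, this gives two properties:
\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} The sum of the classes in $\mathfrak N$ is $\partial'_i$. Up to a scalar, it is their only linear combination in the radical.
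\item\label{N2} The span of $\mathfrak H$ and $\mathfrak N$ contains the radical.
\end{enumerate}

By \ref{S1} and Proposition~\ref{directed}, the subcategory generated by $\mathfrak B$ is $D^b(A_{D_i})$ for a scannable divide $D_i$. Replace $\mathfrak B$ by the projective $A_{D_i}$-modules, and do the same for $\mathfrak H$. This changes neither the spans nor the orthogonality of the blocks.

Now transport the whole collection to $\TT(f)$ and apply Proposition~\ref{curves}. We get curves on $F$, which we put in minimal position without triple points. We keep the names $\mathfrak B,\mathfrak H,\mathfrak N$ for them.

Different blocks are disjoint, and the curves of $\mathfrak N$ are pairwise disjoint. Each of $\mathfrak B$ and $\mathfrak H$ has connected union, since the quiver of a divide is connected. Properties \ref{N1} and \ref{N2} hold in $F$, with $\iota(\partial_i')$ in place of $\partial'_i$.

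By \ref{N1}, the curves of $\mathfrak N$ cut $F$ into exactly two pieces $\Sigma$ and $\Sigma'$, and each curve borders both. Each piece meets $\partial F$, since $\iota(\partial'_i)\neq0$. Comparing with $F'$ gives
\begin{equation}\label{genus}
\gen\Sigma+\gen\Sigma'=\gen F-N+1=\gen f'_i+\gen h .
\end{equation}
The intersection forms on the spans of $\mathfrak B$ and $\mathfrak H$ have ranks $2\gen f'_i$ and $2\gen h$. So the genus of a piece is at least the sum of the contributions of the blocks it contains. By \eqref{genus}, equality holds for both pieces.

\begin{lemma}\label{piece}
Suppose that $\Sigma$ contains exactly one component $\partial_j$ of $\partial F$.
\begin{enumerate}[label=(\alph*)]
\item If $\gen\Sigma=0$, then $f_j$ is smooth.
\item If $\Sigma$ contains $\mathfrak B$ and $\gen\Sigma=\gen f_i'$, then $f_j$ is topologically equivalent to $f'_i$.
\end{enumerate}
\end{lemma}

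\begin{proof}
Cap off $\Sigma$ by the thimbles of $\mathfrak N$. After rounding corners we get a surface $\widehat\Sigma\subset X$ with boundary $K_j$. In case (a) it is a disk, so Fox--Milnor and Lemma~\ref{le} apply. In case (b) we may therefore assume that $\mathfrak B$ is nonempty.

Let $\Sigma_0$ be a regular neighbourhood of $\mathfrak B$, and let $L\subset H_1(F)$ be the span of $\mathfrak B$. We first show that $H_1(\Sigma_0)$ has image $L$.

By Proposition~\ref{curves}(ii), the curves of $\mathfrak B$ cross once for each arrow of $Q_{D_i}$. So $H_1(\Sigma_0)$ modulo the classes of the curves is $H_1(Q_{D_i})$. By Lemma~\ref{complex} this group is generated by chordless cycles. Each chordless cycle corresponds to a nonzero product in $A_{D_i}$. By \ref{W2} it is therefore represented by the boundary of an immersed triangle in $F$. This proves the claim.

Since $f'_i$ is irreducible, the intersection form on $L$ is unimodular. Each boundary circle of $\Sigma_0$ lies in $L$ and is orthogonal to $L$. So it is null-homologous, and it cuts off a subsurface disjoint from $\partial F$. It follows that exactly one component of $F\setminus\Sigma_0$ meets $\partial F$. Let $\Sigma_1\supset\Sigma_0$ be the complement of that component. It has one boundary circle.

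The group $H_1(\Sigma_1)$ is a unimodular orthogonal summand of $H_1(F)$. Each curve of $\mathfrak N$ lies either inside or outside $\Sigma_1$, and their sum is in the radical. So the sum of those inside is zero. As they are linearly independent, there are none. Thus $\Sigma_1\subset\Sigma$. The assumption on the genus now shows that $H_1(\Sigma_1)=L$ and that $\Sigma\setminus\Sigma_1$ is planar.

Let $X_1\subset X$ be the union of $\Sigma_1\times\frac12\mathbb D$ with thin neighbourhoods of the remaining parts of the thimbles of $\mathfrak B$. This is a Lefschetz fibration with fibre $\Sigma_1$ and vanishing cycles $\mathfrak B$. It is a homology ball, since $\mathfrak B$ is a basis of $H_1(\Sigma_1)$.

The binding $\partial\Sigma_1\subset\partial X_1$ is a fibred knot. By the Picard--Lefschetz formula, its Alexander polynomial is $\det(t\chi-\chi^{\mathrm t})$ computed on $L$. This is the Alexander polynomial of $f'_i$.

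The thimbles of $\mathfrak N$ miss $X_1$, because $\mathfrak N$ misses $\Sigma_1$. Hence the closure of $\widehat\Sigma\setminus\Sigma_1$ is an annulus joining this knot to $K_j$. It lies in $X\setminus\operatorname{int}X_1$, which is a homology cobordism. Fox--Milnor and Lemma~\ref{le} finish the proof.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}.}
The topological type of a plane curve germ is determined by the types of its branches and their pairwise intersection multiplicities \cite{Wa}.

\smallskip
\noindent\emph{Case 1:} $r\geq3$. Then $\mathfrak H$ is nonempty. Let $\Sigma'$ be the piece containing it. By \ref{N2}, the image of $H_1(\Sigma')$ contains the radical.

A class in $H_1(\Sigma')$ that maps to the radical is a combination of boundary circles of $\Sigma'$. By \ref{N1} it is then a combination of the $\partial_j$ lying in $\Sigma'$. Hence $\Sigma'$ contains at least $r-1$ of them. So $\Sigma$ contains exactly one, say $\partial_{\sigma(i)}$, and $\iota(\partial'_i)=\pm\partial_{\sigma(i)}$.

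Do this for every $i$. The classes $\pm\partial'_i$ are pairwise distinct, so $\sigma$ is a permutation. It preserves intersection multiplicities, since $\iota$ preserves $\chi$.

If $\mathfrak B$ lies in $\Sigma$, then $\gen\Sigma=\gen f'_i$. Otherwise $\gen\Sigma=0$. By Lemma~\ref{piece}, each $f_{\sigma(i)}$ is either equivalent to $f'_i$ or smooth. On the other hand,
\[
\gen F=\sum_j\gen f_j+\sum_{j<k}(f_j\cdot f_k)-r+1,
\]
and similarly for $f'$. So $\sum_i\gen f_{\sigma(i)}=\sum_i\gen f'_i$. A singular branch has positive genus. Therefore $f_{\sigma(i)}$ is equivalent to $f'_i$ for every $i$.

\smallskip
\noindent\emph{Case 2:} $r=2$. Each piece contains one component of $\partial F$. The radical is generated by $\partial_1=-\partial_2$, so the two intersection multiplicities agree. Now $h$ is a branch too, and Lemma~\ref{piece} applies to both blocks.

If $\mathfrak B$ and $\mathfrak H$ lie in different pieces, or if one of them is empty, the lemma matches the branches of $f$ with those of $f'$. Otherwise one piece is planar, so $f$ has a smooth branch. In that case exchange the roles of $f$ and $f'$. One block is then empty, and the previous argument applies.

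\smallskip
In both cases $f$ and $f'$ are topologically equivalent. Theorem~\ref{main} is proved. \qed

\end{document}
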